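\documentclass[oneside,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Norm convergence and homogenisation on Sierpi\'nski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

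\begin{abstract}
The Laplacian on a Sierpi\'nski carpet is constructed as a limit of operators
on graphs or on Euclidean domains. We show that, for every generalised carpet
in every dimension, the resolvents of both approximations converge in operator
norm at a geometric rate. The same follows for eigenvalues, heat kernels and
the renormalised resistances of Barlow and Bass. These results come from an
abstract theorem which also allows random operators. Our main application is
quantitative stochastic homogenisation on carpets: operators with independent,
identically distributed, uniformly elliptic coefficients converge almost
surely, at a geometric rate, to a deterministic multiple of the Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

A Laplacian on a fractal is usually defined as a limit of operators acting on
varying Hilbert spaces. Mosco convergence and its extension by Kuwae and
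Shioya~\cite{KS} give a language for such limits, but no error estimates.
Mugnolo, Nittka and Post~\cite{MNP} developed a quantitative theory, in which
resolvents are compared in operator norm. They name diffusion on fractals among
the subjects where only strong convergence had been considered.

For finitely ramified fractals much is now known. Post and Simmer~\cite{PS}
proved norm resolvent convergence of graph approximations at a geometric rate.
Kumagai and Kusuoka~\cite{KK} studied homogenisation of random resistances on
nested fractals. In this class, neighbouring cells meet in finitely many points
and renormalisation is a finite dimensional problem. More recently,
Oishi~\cite{Oi} estimated resolvents and heat kernels of resistance forms in
terms of the distance between the underlying resistance spaces.

The Sierpi\'nski carpet is the basic example without such a reduction. Barlow
and Bass~\cite{BB89,BB99} obtained a diffusion on it as a subsequential limit
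of reflecting Brownian motions on the pre-carpets. Kusuoka and Zhou~\cite{KZ}
gave a construction based on graphs. Barlow, Bass, Kumagai and
Teplyaev~\cite{BBKT} proved that the resulting Dirichlet form is unique up to a
constant factor. This left open whether the factor depends on the subsequence,
and whether the resistances $\mathcal R_n\asymp\rho^n$ of the
pre-carpets~\cite{BB90} converge after division by $\rho^n$. Cao and
Chen~\cite{CC} proved that they do converge. Resistances and eigenvalues have
been computed numerically in~\cite{BBS,BHS}. However, we are not aware of a rate
of convergence for any carpet, nor of a homogenisation theorem for random
coefficients on a carpet, even without a rate.

In this article we prove both. Let $A$ be the Laplacian on a generalised carpet.
Let $A_n$ be the renormalised operator on the $n$-th graph or pre-carpet, with
constant or with i.i.d.\ uniformly elliptic coefficients. We show that there are
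deterministic constants $\gamma>0$ and $\theta<1$ such that, after
identification of the Hilbert spaces,
\begin{equation}\label{eq:intro}
 \E\,\bigl\|(1+\gamma A_n)^{-1}-(1+A)^{-1}\bigr\|^2\le C\theta^{2n}.
\end{equation}

Section~\ref{sec:not} fixes the notation and the class of approximation schemes.
Section~\ref{sec:abs} contains the abstract results. The main one is
Theorem~\ref{thm:rate}, which proves~\eqref{eq:intro} for every scheme in this
class. The idea is to linearise at the limit. We divide the difference of the
resolvents by its size and show that it converges to a local bilinear form with
the symmetries of the carpet. By the uniqueness theorem, this form is a multiple
of the energy, so it can be removed by adjusting $\gamma$. Hence the error halves
after a fixed number of levels. The key point is that the difference of the
resolvents is local up to errors \emph{proportional to its own norm}
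(Lemma~\ref{lem:loc}). Improving an estimate by compactness is modelled on the
method of Avellaneda and Lin~\cite{AL}. Applying the a priori theory to
differences of Dirichlet forms is an idea from~\cite{BBKT}. We do not
use~\cite{CC}.

Section~\ref{sec:simple} treats constant coefficients. It gives~\eqref{eq:intro}
for the Kusuoka--Zhou and Barlow--Bass approximations (Theorem~\ref{thm:det}),
and the asymptotics $\mathcal R_n=c\rho^n(1+O(\theta^n))$
(Theorem~\ref{thm:res}).

Random coefficients are the main example and are treated in
Section~\ref{sec:random}. Theorem~\ref{thm:hom} gives almost sure convergence of
resolvents, eigenvalues and heat kernels at a geometric rate, and a quenched
invariance principle. It is a counterpart of the algebraic rates known in
Euclidean space, see for example~\cite{GO,AS}, in a setting without translations
or affine functions. As in~\cite{GO}, fluctuations are controlled by a variance
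inequality for product measures.

\section{Notation}\label{sec:not}

All function spaces are real, and distances refer to the maximum norm. Fix
integers $d\ge2$ and $L\ge3$. Let $F_0=[0,1]^d$, and let $F_1\subset F_0$ be a
union of $m<L^d$ closed cubes of the lattice $L^{-1}\Z^d$. As in~\cite{BBKT}, we
assume the following. The set $F_1$ is invariant under the symmetries of $F_0$,
has connected interior and contains $[0,1]\times\{0\}^{d-1}$. Moreover, if
$B\subset F_0$ is a cube of side $2L^{-j}$, $j\ge1$, with vertices in
$L^{-j}\Z^d$, then the interior of $F_1\cap B$ is connected or empty.

Iterating the pattern gives the \emph{pre-carpet} $F_n$, which is the union of a
family $\Q_n$ of $m^n$ cubes of side $L^{-n}$. The \emph{carpet} is
$F=\bigcap_nF_n$. Let $\mu$ be the probability measure on $F$ with
$\mu(Q)=m^{-n}$ for $Q\in\Q_n$. It vanishes on hyperplanes. (Otherwise, zooming
in at a density point would give a hyperplane of full measure.) We put
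$H=L^2(F,\mu)$, write $u_Q$ for the mean of $u$ over $Q$, and set
$\Pi_ju=\sum_{Q\in\Q_j}u_Q\1_Q$.

For $Q\in\Q_j$, let $Q^\circ$ be its interior and $\Psi_Q$ the homothety of $F_0$
onto $Q$. The \emph{folding map} $\varphi_Q\colon\R^d\to Q$ is the identity on
$Q$ and is invariant under reflection in each hyperplane $\{x_i=p\}$,
$p\in L^{-j}\Z$. We call a Dirichlet form $(a,V)$ on $H$ \emph{invariant} if,
for all $j$, all $Q,Q'\in\Q_j$, every isometry $\Phi$ of $Q$ onto $Q'$ and all
$u\in V$, we have $u\circ\Phi\circ\varphi_Q\in V$ and
\begin{equation}\label{eq:inv}
 a(u\circ\Phi\circ\varphi_Q)=a(u\circ\varphi_{Q'}),\qquad
 a(u)=m^{-j}\sum_{Q''\in\Q_j}a(u\circ\varphi_{Q''}).
\end{equation}
Here $a(u)=a(u,u)$. This is Definition~2.15 of~\cite{BBKT}. We use the following
known facts.

\begin{theorem}\label{thm:known}\mbox{}
\begin{enumerate}[\upshape(a)]
\item Up to a positive factor, there is exactly one non-zero, local, regular,
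conservative, invariant Dirichlet form $(a,V)$ on $H$
\cite[Proposition~1.1, Theorem~1.2]{BBKT}.
\item The form is self-similar \cite{BBKT}, \cite[Section~5]{Hi}. A function
$u\in C(F)$ lies in $V$ if and only if $u\circ\Psi_Q\in V$ for all $Q\in\Q_j$.
In this case $a(u)=\rho^j\sum_{Q\in\Q_j}a(u\circ\Psi_Q)$, where $\rho>0$ is a
constant.
\item Put $\tau=m\rho=L^{d_w}$ and $m=L^{d_f}$. Then $d_w\ge2$. For $t\le1$, the
heat kernel $p_t(x,y)$ of $a$ is bounded above and below by expressions
$Ct^{-d_f/d_w}\exp\bigl(-c(|x-y|^{d_w}/t)^{1/(d_w-1)}\bigr)$ \cite{BB99,BBKT}.
\item The energy measures of $a$ vanish on $\partial Q$ for all $Q\in\Q_j$ and
all $j$ \cite[Proposition~4.15, Section~5]{Hi}.
\end{enumerate}
\end{theorem}

We fix such a form and denote its operator by $A$. For $u\in H$ put
\[
 b_j(u)=(\tau m)^j\iint_{|x-y|\le L^{-j}}|u(x)-u(y)|^2\,d\mu\,d\mu,\qquad
 [u]^2=\sup_{j\ge0}b_j(u).
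\]
Note that
\begin{equation}\label{eq:Pi}
 \|u-\Pi_ju\|^2\le\tau^{-j}b_j(u).
\end{equation}

Let $A'$ be a non-negative self-adjoint operator in a closed subspace of $H$,
and let $P'$ be the projection onto this subspace. We call
$X(t)=(1+tA')^{-1}P'$, $t>0$, a \emph{resolvent family}. Every self-adjoint $X$
with $0\le X\le1$ equals $X(1)$ for exactly one such family, and
\begin{equation}\label{eq:fs}
 X(st)=f_s(X(t)),\qquad f_s(x)=\frac{x}{1+(s-1)(1-x)} .
\end{equation}
For two families and $q>0$, the resolvent equation gives
\begin{equation}\label{eq:id}
 X(t)-Y(t)=q^{-1}\bigl(1+(q-1)X(t)\bigr)\bigl(X(t/q)-Y(t/q)\bigr)
 \bigl(1+(q-1)Y(t)\bigr).
\end{equation}
Each of the two outer factors has norm at most $\max\{1,q\}$.

For a random operator $T$ we use the mean square norm
\[
 \tn T=\sup_{\|f\|=1}\bigl(\E\|Tf\|^2\bigr)^{1/2}.
\]
This is the norm of $T$ as an operator from $H$ to the space of square integrable
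$H$-valued random variables. We have $\|\E T\|\le\tn T$. We also have
$\tn{XTY}\le(\operatorname{ess\,sup}\|X\|)\,\tn T\,\|Y\|$, provided that $Y$ is
deterministic.

A \emph{chart of type $(i,i')$} consists of an open cube $O$ with vertices in
$L^{-i}\Z^d$ and a similarity $\Phi$ with the following properties. It maps
$L^{-i}\Z^d$ onto $L^{-i'}\Z^d$, and it maps $F_i\cap O$ onto $F_{i'}\cap O'$,
where $O'=\Phi(O)$. It then maps $F_{i+k}\cap O$ onto $F_{i'+k}\cap O'$ for all
$k$. We write $Wu=m^{(i-i')/2}\1_O\cdot(u\circ\Phi)$. This is a partial isometry
of $H$, which maps $L^2(F\cap O')$ onto $L^2(F\cap O)$. If $O=Q^\circ$ with
$Q\in\Q_i$, we speak of a \emph{cell chart}. By Theorem~\ref{thm:known}(a,b),
$W$ maps $V\cap C_c(F\cap O')$ onto $V\cap C_c(F\cap O)$, and on this space
\begin{equation}\label{eq:W}
 \tau^{-i}a(Wu)=\tau^{-i'}a(u).
\end{equation}

\begin{definition}\label{def:adm}
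For $n\ge0$, let $A_n$ be a random non-negative self-adjoint operator in a fixed
closed subspace $H_n\subset H$. Denote its form by $a_n$, the projection onto
$H_n$ by $P_n$, and its resolvent family by $R^n(t)$. Put
$s_n(t)=t^{1/d_w}+L^{-n}$. We call $(A_n)$ an \emph{admissible scheme} if the
following hold with deterministic constants $C,c>0$ and $\vartheta\in[1/2,1)$.
\begin{enumerate}[\upshape({A}1)]
\item $\1\in H_n$ and $A_n\1=0$.
\item For all Borel sets $E,E'$ and all $t>0$,
\[
 \|\1_ER^n(t)\1_{E'}\|\le C\exp\bigl(-c\dist(E,E')/s_n(t)\bigr).
\]
\item For every chart of type $(i,i')$ and every $k\ge0$, there is a coupling of
the laws of $A_{i+k}$ and $A_{i'+k}$ under which, for all Borel sets
$E\subset O$ and all $t>0$,
\[
 \bigl\|\1_E\bigl(R^{i+k}(\tau^{-i}t)-WR^{i'+k}(\tau^{-i'}t)W^*\bigr)\bigr\|
 \le C\exp\bigl(-cL^i\dist(E,O^c)/s_k(t)\bigr).
\]
\item $b_j(u)\le Ca_n(u)$ for $j\le n$ and $u$ in the domain of $a_n$.
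\item $\E\|R^n(1)-\E R^n(1)\|^2\le C\vartheta^{2n}$.
\end{enumerate}
Conditions (A1)--(A4) are required for every realisation.
\end{definition}

The definition concerns only the law of each $A_n$, and it does not involve the
limit operator. By~\eqref{eq:id}, condition (A5) extends to $R^n(t)$, locally
uniformly in $t>0$. We write $A_\infty=A$, $s_\infty(t)=t^{1/d_w}$ and
$R=R^\infty(1)$.

\begin{lemma}\label{lem:limit}
Conditions \textup{(A1)--(A4)} hold for $n=\infty$ and $k=\infty$.
\end{lemma}

\begin{proof}
Condition (A1) is clear. Condition (A4) follows from the lower heat kernel bound
and $2ta(u)\ge\iint p_t(x,y)|u(x)-u(y)|^2\,d\mu\,d\mu$ with $t=\tau^{-j}$.

Let $T_r$ be the first time at which the diffusion is at distance at least $r$
from its starting point. The upper heat kernel bound gives
$\mathbf P_x(T_r\le t)\le C\exp(-c(r^{d_w}/t)^{1/(d_w-1)})$, see
\cite[Section~3]{Ba}. By integration, for $n=\infty$,
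\begin{equation}\label{eq:exit}
 \mathbf E_x\,e^{-T_r/t}\le C\exp\bigl(-cr/s_n(t)\bigr).
\end{equation}
The left side is the probability that $T_r$ precedes an independent exponential
time of mean $t$. So~\eqref{eq:exit} bounds $\1_ER^n(t)\1_{E'}$ on $L^\infty$,
with $r=\dist(E,E')$. This operator is a contraction on $L^1$, and interpolation
gives (A2).

Let $R^n_O(t)$ be the resolvent of the process killed on leaving $O$. In the same
way we obtain
\[
 \|\1_E(R^n(t)-R^n_O(t))\|\le C\exp\bigl(-c\dist(E,O^c)/s_n(t)\bigr).
\]
By~\eqref{eq:W}, we have
$R^\infty_O(\tau^{-i}t)=WR^\infty_{O'}(\tau^{-i'}t)W^*$. This proves (A3).
\end{proof}

\section{Abstract results}\label{sec:abs}

Throughout this section $(A_n)$ is an admissible scheme. The constants $C,c>0$,
and those implicit in $\lesssim$, depend only on the scheme and may change from
line to line.

\subsection{Local forms}

For $Q,Q'\in\Q_j$ we put $|Q,Q'|=L^j\dist(Q,Q')$. The first lemma is a variant of
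the argument that identifies form domains with Besov spaces, compare~\cite{GHL}.

\begin{lemma}\label{lem:block}
Let $T$ be a bounded self-adjoint operator with $T\1=0$. Suppose that
$\|\1_QT\1_{Q'}\|\le\eta e^{-c|Q,Q'|}$ for all $Q,Q'\in\Q_j$. Then
\[
 \|T\|\lesssim\eta,\qquad \|Tu\|\lesssim\eta\tau^{-j/2}[u],\qquad
 |\ip{Tu}v|\lesssim\eta\tau^{-j}[u][v].
\]
\end{lemma}

\begin{proof}
The sums $\sum_{Q'}e^{-c|Q,Q'|}$ are uniformly bounded, so Schur's test gives the
first estimate. If $|Q,Q'|\le L^l$ with $l\ge0$, then the points of $Q$ and $Q'$
are at distance at most $L^{l+1-j}$. By Jensen's inequality,
\[
 \sum_{|Q,Q'|\le L^l}m^{-j}|u_Q-u_{Q'}|^2\le\tau^{-j}(\tau m)^{l+1}[u]^2 ,
\]
where we use $b_0$ if $l+1>j$. Summation over $l$ yields
\begin{equation}\label{eq:sum}
 \sum_{Q,Q'}e^{-c|Q,Q'|}m^{-j}|u_Q-u_{Q'}|^2\lesssim\tau^{-j}[u]^2 .
\end{equation}
Since $T$ is symmetric and $T\1=0$, we have
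\begin{align*}
 \1_QT\Pi_ju&=\sum_{Q'}(u_{Q'}-u_Q)\,\1_QT\1_{Q'},\\
 \ip{T\Pi_ju}{\Pi_jv}
 &=-\frac12\sum_{Q,Q'}\ip{T\1_{Q'}}{\1_Q}(u_Q-u_{Q'})(v_Q-v_{Q'}).
\end{align*}
As $\|\1_Q\|^2=m^{-j}$, Cauchy--Schwarz and~\eqref{eq:sum} show that
$\|T\Pi_ju\|\lesssim\eta\tau^{-j/2}[u]$ and
$|\ip{T\Pi_ju}{\Pi_jv}|\lesssim\eta\tau^{-j}[u][v]$. The terms containing
$u-\Pi_ju$ or $v-\Pi_jv$ are now estimated by~\eqref{eq:Pi}.
\end{proof}

The closed form of a resolvent family $X(t)$ is the monotone limit of
$t^{-1}\ip{(1-X(t))u}{u}$ as $t\downarrow0$. Applying the lemma to
$T=1-R^\infty(\tau^{-j})$ and using (A4), we find
\begin{equation}\label{eq:besov}
 V=\{u\in H:[u]<\infty\},\qquad a(u)\asymp[u]^2 .
\end{equation}
In particular, by~\eqref{eq:Pi}, $A$ has compact resolvent and its kernel
consists of the constants.

The next lemma is the linearised version of the uniqueness theorem. The form $B$
need not have a sign.

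\begin{lemma}\label{lem:rigid}
Let $B$ be a symmetric bilinear form on $V$ with $|B(u,u)|\le Ca(u)$. Assume that
\begin{enumerate}[\upshape(i)]
\item $B(u,v)=0$ if $u$ and $v$ have disjoint supports;
\item $B(Wu,Wv)=B(u,v)$ for every cell chart of type $(i,i)$ and all
$u,v\in V\cap C_c(F\cap O')$.
\end{enumerate}
Then $B=b\,a$ for some $b\in\R$.
\end{lemma}

\begin{proof}
Choose $\eps>0$ such that $\tilde a=a+\eps B$ lies between $a/2$ and $3a/2$. Then
$\tilde a$ is closed with domain $V$, and $\tilde a(\1,\cdot)=0$. By (i),
$\tilde a(u,v)=0$ whenever $u$ is constant near the support of $v$.

Let $u\in V\cap C(F)$ and $w=(0\vee u)\wedge1$. For $\delta>0$, the function $w$
is constant near the support of $(u-1-\delta)^+$ and near that of $(u+\delta)^-$.
As $\delta\downarrow0$, these functions converge weakly in $V$ to $(u-1)^+$ and
$u^-$. Hence $\tilde a(w,u-w)=0$, and therefore $\tilde a(w)\le\tilde a(u)$. So
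$\tilde a$ is a regular, strongly local, conservative Dirichlet form.

Its energy measures are defined by
$\int v\,d\tilde\Gamma(u)=\tilde a(u,uv)-\frac12\tilde a(u^2,v)$. An inequality
between strongly local regular forms passes to their energy measures (the
domination principle, see~\cite{Mo}). By Theorem~\ref{thm:known}(d),
$\tilde\Gamma(u)$ therefore vanishes on the boundaries of all cubes.

Let $\Phi$ be an isometry of $Q\in\Q_j$ onto $Q'\in\Q_j$. Let $u,u'\in V\cap C(F)$
satisfy $u=u'\circ\Phi$ on $F\cap Q$. For $v\in V\cap C_c(F\cap Q'^\circ)$, the
integral $\int v\,d\tilde\Gamma(u')$ does not change if $u'$ is multiplied by a
cut-off function in $V\cap C_c(F\cap Q'^\circ)$ that equals $1$ near the support
of $v$. So (ii) and~\eqref{eq:W} give
$\int Wv\,d\tilde\Gamma(u)=\int v\,d\tilde\Gamma(u')$. Letting $v$ increase to
$\1_{Q'^\circ}$, we get
\[
 \tilde\Gamma(u)(Q^\circ)=\tilde\Gamma(u')(Q'^\circ).
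\]
A folding map sends every cube of $\Q_j$ isometrically onto its target. It
follows that, for every $u\in V\cap C(F)$,
\[
 \tilde a(u\circ\Phi\circ\varphi_Q)=m^j\,\tilde\Gamma(u)(Q'^\circ)
 =\tilde a(u\circ\varphi_{Q'}).
\]
Summing over $Q'$ gives the second identity in~\eqref{eq:inv}. The compositions
are bounded operators on $V$, because $a$ is invariant. Hence both identities
extend to $V$ by density. Thus $\tilde a$ is invariant, and
Theorem~\ref{thm:known}(a) shows that it is a multiple of $a$.
\end{proof}

\subsection{Limit points}

\begin{proposition}\label{prp:points}
There is $C_0\ge1$ with the following property. Every sequence of integers
$k\to\infty$ has a subsequence for which there is $\gamma\in[1/C_0,C_0]$ such that
\[
 \E\|R^{k+h}(\gamma)-R\|^2\to0\qquad\text{for every }h\ge0 .
\]
\end{proposition}

\begin{proof}
By (A4) and~\eqref{eq:Pi}, we have
\begin{equation}\label{eq:cpt}
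 \|R^n(1)-\Pi_jR^n(1)\Pi_j\|\lesssim\tau^{-j/2}\qquad(j\le n).
\end{equation}
So along a subsequence, $\E R^{k+h}(1)$ converges in norm for every $h$. Let
$X_h(t)$ be the resolvent family of the limit and $a'_h$ its closed form. By (A5)
and~\eqref{eq:id}, $\E\|R^{k+h}(t)-X_h(t)\|^2\to0$ for every $t>0$.

Hence $X_h(t)\1=\1$, and $X_h$ satisfies (A2) with $s_\infty(t)$ in place of
$s_n(t)$. Lemma~\ref{lem:block}, applied to $1-X_h(\tau^{-j})$, gives
$a_h'(u)\lesssim[u]^2$.

For the converse, choose realisations with $R^{k+h}(1)\to X_h(1)$, and let
$f\in H$. Then $u_k=R^{k+h}(1)f$ converges to $u=X_h(1)f$, and
\[
 a_{k+h}(u_k)=\ip{f-u_k}{u_k}\to\ip{f-u}{u}=a'_h(u).
\]
By (A4), $[u]^2\lesssim a'_h(u)$. Such $u$ form a core, and $[\,\cdot\,]$ is lower
semicontinuous, so this holds on the whole form domain. In view
of~\eqref{eq:besov}, $a'_h$ has domain $V$ and $a/C_0\le a'_h\le C_0a$, where
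$C_0$ depends only on the scheme.

We have $a'_h(u,v)=\lim_{t\to0}t^{-1}\ip{(1-X_h(t))u}v$, and
$t^{-1}\exp(-ct^{-1/d_w})\to0$. Thus the limits of (A2) and (A3) show that $a'_h$
satisfies (i) and (ii) of Lemma~\ref{lem:rigid}. So $a'_h=a/\gamma^{(h)}$ with
$\gamma^{(h)}\in[1/C_0,C_0]$.

Finally, take a cell chart of type $(1,0)$ and a non-constant
$u\in V\cap C_c(F\cap F_0^\circ)$. The limit of (A3) gives
$a'_{h+1}(Wu)=\tau a'_h(u)$. Comparing with~\eqref{eq:W}, we see that
$\gamma^{(h)}=\gamma$ does not depend on $h$. Hence $X_h(\gamma)=R$ for all $h$.
\end{proof}

\subsection{Localisation}

Put $I=[1/(2C_0),2C_0]$. For $\gamma\in I$ and $0\le j\le n$, the error at length
scale $L^{-j}$ is
\[
 D^n_j=D^n_j(\gamma)=R^n(\gamma\tau^{-j})-R^\infty(\tau^{-j}).
\]
All estimates below are uniform in $\gamma\in I$. We always apply~\eqref{eq:id}
with the deterministic family on the right. This gives
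\begin{equation}\label{eq:shift}
 \tn{D^n_j}\le\tau^{|j-j'|}\,\tn{D^n_{j'}} .
\end{equation}

Conditions (A2) and (A3) say that $D_j^n$ is local up to small absolute errors.
This is not enough, since we are going to divide $D_j^n$ by its norm. The next
lemma provides relative errors.

\begin{lemma}\label{lem:loc}
Let $j,k\ge0$, $r\ge1$ and $D=D^{j+k}_j$.
\begin{enumerate}[\upshape(a)]
\item If $\dist(E,E')\ge rL^{-j}$, then
$\tn{\1_ED\1_{E'}}\lesssim e^{-cr}(\tn D+2^{-k})$.
\item Consider a chart of type $(i,i')$ with $i\le j$. Put $j'=j-i+i'$ and
$\hat D=D^{j'+k}_{j'}$, coupled to $D$ as in \textup{(A3)}. If
$\dist(E,O^c)\ge rL^{-j}$ and $E\subset O$, then
\[
 \tn{\1_E(D-W\hat DW^*)\1_E}\lesssim e^{-cr}\bigl(\tn D+\tn{\hat D}+2^{-k}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le l\le k$ put $D_l=D^{j+k}_{j+l}$ and
\[
 M_l=1+(\tau-1)R^\infty(\tau^{-j-l}),\qquad
 N_l=1+(\tau-1)R^{j+k}(\gamma\tau^{-j-l}).
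\]
These two operators have norm at most $\tau$. By~\eqref{eq:id}
and~\eqref{eq:shift}, for $l<k$,
\[
 D_l=\tau^{-1}N_lD_{l+1}M_l,\qquad \tn{D_{l+1}}\le\tau^{l+1}\tn D .
\]
Let $\chi_l$ be the indicator function of the closed neighbourhood of $E$ of
radius
\[
 \frac r8\,L^{-j}\sum_{0\le p<l}(2/L)^p\le\frac{3r}8\,L^{-j},
\]
and define $\chi'_l$ in the same way from $E'$. We may assume that $E$ and $E'$
are closed. The radius grows by $r2^lL^{-j-l}/8$ from $l$ to $l+1$. So (A2) gives
\[
 \|\chi_lN_l(1-\chi_{l+1})\|+\|(1-\chi'_{l+1})M_l\chi'_l\|\lesssim e^{-cr2^l}.
\]
Consequently, in the norm $\tn\cdot$,
\begin{equation}\label{eq:step}
 \chi_lD_l\chi'_l=\tau^{-1}(\chi_lN_l\chi_{l+1})\,D_{l+1}\,(\chi'_{l+1}M_l\chi'_l)
 +O\bigl(\tau^le^{-cr2^l}\tn D\bigr).
\end{equation}

(a) Put $x_l=\tn{\chi_lD_l\chi'_l}$ and $S=\tn D$. Then~\eqref{eq:step} gives the
first of the inequalities
\begin{equation}\label{eq:rec}
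 x_l\le\tau x_{l+1}+C\tau^le^{-cr2^l}S\quad(l<k),\qquad x_k\le Ce^{-crL^k}.
\end{equation}
The second follows from (A2), applied to each of the two resolvents in $D_k$,
because the supports of $\chi_k$ and $\chi'_k$ are at distance at least
$rL^{-j}/4$. Iterating, and decreasing $c$ in the last step, we obtain
\[
 x_0\lesssim\tau^ke^{-crL^k}+S\sum_{l\ge0}\tau^{2l}e^{-cr2^l}
 \lesssim e^{-cr}(2^{-k}+S).
\]

(b) Take $E'=E$, so that $\chi'_l=\chi_l$. The support of $\chi_l$ has distance at
least $rL^{-j}/2$ from $O^c$. Define $\hat D_l,\hat M_l,\hat N_l$ as above, with
$j'$ in place of $j$. Apply~\eqref{eq:step} to these operators and to the set
$\Phi(E)$, and conjugate by $W$. This gives~\eqref{eq:step} for
$W\hat D_lW^*$, $W\hat M_lW^*$ and $W\hat N_lW^*$, with the same functions
$\chi_l$ and with $\tn{\hat D}$ in the error term. By (A3) and
Lemma~\ref{lem:limit},
\[
 \|\chi_l(N_l-W\hat N_lW^*)\chi_{l+1}\|+\|\chi_{l+1}(M_l-W\hat M_lW^*)\chi_l\|
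 \lesssim e^{-crL^l}.
\]
Subtract the two versions of~\eqref{eq:step}. Then
$x_l=\tn{\chi_l(D_l-W\hat D_lW^*)\chi_l}$ satisfies the first inequality
in~\eqref{eq:rec} with $S=\tn D+\tn{\hat D}$. The second is a direct consequence
of (A3). We conclude as in (a).
\end{proof}

The carpet has only finitely many local patterns. This allows us to bound the
error at every scale by finitely many errors at scale one.

\begin{proposition}\label{prp:unif}
There is an integer $j_0\ge1$ such that, with
\[
 \omega_k(\gamma)=\max_{0\le h\le j_0}\tn{D_0^{k+h}(\gamma)},
\]
we have for all $j,k\ge0$ and $Q,Q'\in\Q_j$
\[
 \tn{D_j^{j+k}}\lesssim\omega_k(\gamma)+2^{-k},\qquad
 \tn{\1_QD^{j+k}_j\1_{Q'}}\lesssim e^{-c|Q,Q'|}\bigl(\omega_k(\gamma)+2^{-k}\bigr).
\]
\end{proposition}

\begin{proof}
For $v\in L^{-i}\Z^d$ consider the open cube $O=v+(-L^{-i},L^{-i})^d$. Its pattern
is the list of those of its $2^d$ subcubes that belong to $\Q_i$. There are
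finitely many patterns, so there is $i_0$ such that every pattern that occurs at
all occurs at some level $i'\le i_0$. Hence $O$ carries a chart of type $(i,i')$
with $i'\le i_0$.

Let $p$ be an integer with $L^p\ge12$, to be fixed below. For $j\ge p$ put
$i=j-p$ and
\[
 D=D_j^{j+k},\qquad S=\max_{i'\le i_0}\tn{D^{i'+p+k}_{i'+p}} .
\]
Given $Q\in\Q_j$, choose $v\in L^{-i}\Z^d$ within $L^{-i}/2$ of its centre. Let
$E$ be the closed cube with centre $v$ and radius $3L^{-i}/4$. It contains every
$Q'\in\Q_j$ with $|Q,Q'|\le L^p/8$. There are $O(L^{pd})$ such cubes. For each of
them, Lemma~\ref{lem:loc}(b) with $r=L^p/4$ gives
\[
 \tn{\1_QD\1_{Q'}}+\tn{\1_{Q'}D\1_Q}\lesssim S+e^{-cL^p}(\tn D+2^{-k}).
\]
For the other cubes we use Lemma~\ref{lem:loc}(a). Schur's test now yields
\[
 \tn D\le CL^{pd}\bigl(S+e^{-cL^p}(\tn D+2^{-k})\bigr),
\]
where $C$ and $c$ do not depend on $p$. Fix $p$ with $CL^{pd}e^{-cL^p}\le1/2$.
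Since $\tn D\le1$ is finite, we can absorb it and obtain
$\tn D\lesssim S+2^{-k}$.

Put $j_0=i_0+p$. By~\eqref{eq:shift}, $S\le\tau^{j_0}\omega_k(\gamma)$. This proves
the first estimate for $j\ge p$. For $j<p$ it follows from~\eqref{eq:shift}
alone. The second estimate follows from the first and Lemma~\ref{lem:loc}(a).
\end{proof}

\subsection{The rate of convergence}

We can now prove the main abstract result.

\begin{theorem}\label{thm:rate}
For every admissible scheme there are $\gamma>0$, $\theta\in(0,1)$ and $C>0$ such
that
\[
 \E\,\bigl\|(1+\gamma A_n)^{-1}P_n-(1+A)^{-1}\bigr\|^2\le C\theta^{2n}
 \qquad\text{for all }n\ge0 .
\]
\end{theorem}

\begin{proof}
Let $\gamma_k$ minimise the continuous function $\omega_k(\cdot)$ on $I$, and put
\[
 \omega_k=\omega_k(\gamma_k),\qquad \eta_k=\omega_k+\vartheta^k .
\]
By Proposition~\ref{prp:points}, $\eta_k\to0$. Moreover, all accumulation points
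of $(\gamma_k)$ lie in $[1/C_0,C_0]$. Indeed, suppose that $\gamma_k\to\gamma'$
along a subsequence to which that proposition applies, with constant $\gamma$.
Then $R^k(\gamma_k)$ converges both to $R^\infty(\gamma'/\gamma)$ and to $R$, so
$\gamma'=\gamma$.

We claim that there is $J$ with $\vartheta^J\le1/4$ such that
\begin{equation}\label{eq:claim}
 \omega_{k+J}\le\eta_k/4\qquad\text{for all sufficiently large }k .
\end{equation}
Suppose not. Then for every large $j$ we can choose $k=k(j)\ge j$ with
\begin{equation}\label{eq:contra}
 \omega_{k+j}>\eta_k/4,\qquad \tau^{2j}\eta_k\to0\quad(j\to\infty).
\end{equation}
In Steps 1 and 2 we write $\eta=\eta_k$, all errors are taken with
$\gamma=\gamma_k$, and all limits refer to $j\to\infty$.

\smallskip
\emph{Step 1: the linearised form.} For $0\le h\le j_0$ put
\[
 n=k+j+h,\qquad q=\tau^{j+h},\qquad T=D^n_{j+h},\qquad
 B^h_j(u,v)=\frac q\eta\,\ip{(\E T)u}v .
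\]
The operator $\E T$ is self-adjoint and annihilates $\1$. By
Proposition~\ref{prp:unif}, Lemma~\ref{lem:block} and~\eqref{eq:besov},
\begin{equation}\label{eq:T}
 \tn T\lesssim\eta,\qquad \|(\E T)R\|\lesssim\eta q^{-1/2},\qquad
 |B^h_j(u,v)|\lesssim a(u)^{1/2}a(v)^{1/2}.
\end{equation}
Passing to a subsequence, we may assume that $B^h_j$ converges pointwise on
$V\times V$ to a form $B^h$, for each $h\le j_0$.

Let $u,v\in V$ have disjoint supports, at distance $\delta>0$. By
Lemma~\ref{lem:loc}(a),
\[
 |B^h_j(u,v)|\lesssim\tau^je^{-c\delta L^j}\|u\|\|v\|\to0 .
\]
Next, take a cell chart of type $(i,i)$ and $u,v\in V\cap C_c(F\cap O')$. Let
$\delta>0$ be the distance of the supports of $Wu$ and $Wv$ from $O^c$. The
operator $\hat D$ in Lemma~\ref{lem:loc}(b) has the same law as $T$. So that lemma
gives the same bound for $|B^h_j(Wu,Wv)-B^h_j(u,v)|$. By Lemma~\ref{lem:rigid},
$B^h=b^{(h)}a$ for some $b^{(h)}\in\R$.

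For a cell chart of type $(1,0)$, Lemma~\ref{lem:loc}(b) gives in the same way
$B^{h+1}(Wu,Wu)=\tau B^h(u,u)$. By~\eqref{eq:W}, $b^{(h)}=b$ is therefore
independent of $h$.

\smallskip
\emph{Step 2: adjusting the time scale.} Fix $h$ and put $M=1+(q-1)R$.
By~\eqref{eq:id},
\[
 D^n_0=q^{-1}\bigl(M+(q-1)D^n_0\bigr)TM .
\]
We have $\|M\|\le q$, and $\tn{D_0^n}\lesssim q\eta$ by~\eqref{eq:shift}. Since
$D^n_0$ is self-adjoint, Cauchy--Schwarz gives
$\|\E(D^n_0T)\|\le\tn{D^n_0}\,\tn T$. Taking expectations and
using~\eqref{eq:contra} and~\eqref{eq:T}, we get
\[
 \E D^n_0=q^{-1}M(\E T)M+O(q^2\eta^2)=q\,R(\E T)R+o(\eta)
\]
in operator norm.

The operator $q\eta^{-1}R(\E T)R$ has the form $(f,g)\mapsto B^h_j(Rf,Rg)$. The
map $R\colon H\to V$ is compact, and the forms $B_j^h$ are uniformly bounded on
$V$. Hence this operator converges \emph{in norm} to the operator with form
$b\,a(Rf,Rg)$, which is $bR(1-R)$. By (A5), we also have
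$\tn{D_0^n-\E D^n_0}\lesssim\vartheta^n\le\vartheta^j\eta$. Altogether,
\[
 R^n(\gamma_k)=R+b\eta\,R(1-R)+o(\eta)\qquad\text{in the norm }\tn\cdot .
\]
Put $s=1+b\eta$. Then $s\gamma_k\in I$ for large $j$, and
$f_s(x)=x-b\eta\,x(1-x)+O(\eta^2)$ uniformly on $[0,1]$. By~\eqref{eq:fs},
\[
 R^n(s\gamma_k)=R^n(\gamma_k)-b\eta\,R^n(\gamma_k)\bigl(1-R^n(\gamma_k)\bigr)
 +O(\eta^2)=R+o(\eta).
\]
This holds for all $h\le j_0$ with the same $s$. Thus $\omega_{k+j}=o(\eta_k)$,
which contradicts~\eqref{eq:contra}. The claim~\eqref{eq:claim} is proved.

\smallskip
\emph{Step 3: convergence of $\gamma_k$.} By~\eqref{eq:claim}, we have
$\eta_{k+J}\le\eta_k/2$ for large $k$. Hence $\eta_k\lesssim\theta^k$ with
$\theta=2^{-1/J}\ge\vartheta$.

Now put $s=\gamma_{k+1}/\gamma_k$. As $j_0\ge1$, we have
$\tn{R^{k+1}(\gamma_k)-R}\le\omega_k$. By~\eqref{eq:id}, this implies
$\tn{R^{k+1}(\gamma_{k+1})-R^\infty(s)}\lesssim\omega_k$. Since also
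$\tn{R^{k+1}(\gamma_{k+1})-R}\le\omega_{k+1}$, we obtain
$\|R^\infty(s)-R\|\lesssim\theta^k$. Testing with a non-constant eigenfunction of
$A$ gives $|s-1|\lesssim\theta^k$.

So $\gamma_k$ converges to some $\gamma\in I$, and
$|\gamma_k-\gamma|\lesssim\theta^k$. It follows that
\[
 \|\E R^n(\gamma)-R\|\le\tn{R^n(\gamma)-R}\lesssim\theta^n .
\]
Together with (A5), this proves the theorem.
\end{proof}

\begin{remark}
Theorem~\ref{thm:rate} gives resolvent estimates of the type studied
in~\cite{MNP}. The identification operators are $P_n\colon H\to H_n$ and the
inclusion $H_n\subset H$. Because the proof uses compactness, it does not give a
numerical value for $\theta$.
\end{remark}

\subsection{Functional calculus and spectral convergence}

Let $\lambda_k$ and $\lambda^n_k$ be the min--max values of $A$ and $A_n$, with
$\lambda_k^n=\infty$ if $k>\dim H_n$.

\begin{corollary}\label{cor:spec}
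Let $\gamma$ and $\theta$ be as in Theorem~\ref{thm:rate}, and put
$\Delta_n=\|R^n(\gamma)-R\|$. Almost surely, $\Delta_n\le\theta^{n/2}$ for all
large $n$. Moreover, for every $t>0$,
\[
 \sup_k\Bigl|\frac1{1+\gamma\lambda^n_k}-\frac1{1+\lambda_k}\Bigr|\le\Delta_n,
 \qquad \|e^{-t\gamma A_n}P_n-e^{-tA}\|\le C_t\Delta_n .
\]
\end{corollary}

\begin{proof}
The first statement follows from Chebyshev's inequality and the Borel--Cantelli
lemma, whatever the joint law of the $A_n$. The second is the min--max principle.
For the third, note that $x\mapsto e^{t-t/x}$ extends from $(0,1]$ to a function
in $C_c^\infty(\R)$ that vanishes at $0$. By Fourier inversion, such a function is
Lipschitz on self-adjoint operators. We apply it to $R^n(\gamma)$ and $R$.
\end{proof}

\section{Simple examples}\label{sec:simple}

\subsection{Graphs and pre-carpets}

We describe two models, with coefficients $\sigma_e\in[1/\Lambda,\Lambda]$ for a
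fixed $\Lambda\ge1$.

In the \emph{graph model}, $H_n$ is the range of $\Pi_n$. The index $e=\{Q,Q'\}$
runs over the pairs of cubes in $\Q_n$ with a common $(d-1)$-dimensional face, and
\[
 a_n(u)=\rho^n\sum_{e=\{Q,Q'\}}\sigma_e\,(u_Q-u_{Q'})^2 .
\]

In the \emph{pre-carpet model}, $\mu_n$ is the normalised Lebesgue measure on
$F_n$. The index $e$ runs over $\Q_n$, and the form on $L^2(F_n,\mu_n)$ is
\[
 a_n(u)=(\tau/L^2)^n\sum_{e\in\Q_n}\sigma_e\int_e|\nabla u|^2\,d\mu_n,
 \qquad u\in H^1(\operatorname{int}F_n).
\]
To identify $L^2(F_n,\mu_n)$ with $H$, choose an isomorphism of measure spaces
$\kappa\colon(F,\mu)\to(F_0,\mu_0)$ that commutes with the symmetries of the cube.
It exists because both measures are non-atomic and vanish on hyperplanes. Indeed,
one defines $\kappa$ on the chamber $\{0<x_1<\dots<x_d<1/2\}$ and extends it by
symmetry. The map that equals $\Psi_Q\kappa\Psi_Q^{-1}$ on each $Q\in\Q_n$ induces
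a unitary operator from $L^2(F_n,\mu_n)$ onto $H_n=H$. It moves points by at most
$L^{-n}$ and is compatible with all charts of type $(i,i')$, when used at levels
$i+k$ and $i'+k$. By~\eqref{eq:cpt}, the choice of $\kappa$ does not matter: one
may instead compare the averages over the cubes of $\Q_n$, at the cost of an error
$O(\tau^{-n/2})$.

\subsection{Some estimates on the unbounded carpet}

Let $\tilde F=\bigcup_nL^nF_n$ be the unbounded pre-carpet. Consider either the
reflecting diffusion on $\tilde F$ with generator
$\operatorname{div}\sigma\nabla$, or the continuous time walk on the unit cubes of
$\tilde F$ with jump rates $\sigma_e$. For all $s\ge1$, the following estimates
hold, with constants depending only on $F$ and $\Lambda$.
\begin{enumerate}[\upshape(E1)]
\item Balls of radius $s$ have volume $\asymp s^{d_f}$. The mean exit time from
such a ball, starting at its centre, is $\asymp s^{d_w}$.
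\item The integral of $|u-\bar u|^2$ over $B(x,s)$ is at most $Cs^{d_w}$ times the
energy of $u$ in $B(x,Cs)$. Here $\bar u$ is the mean of $u$ over $B(x,s)$.
\item The parabolic Harnack inequality holds on cylinders of radius $s$ and
duration $s^{d_w}$.
\end{enumerate}
For $\sigma=1$, these follow from the two-sided heat kernel estimates
in~\cite{BB99} for the diffusion and in~\cite{BB99g} for the walk. They are stable
under bounded changes of the coefficients and of the speed
measure~\cite{BB04,BBK}.

\begin{proposition}\label{prp:models}
Both models satisfy \textup{(A1), (A2), (A4)} and~\eqref{eq:exit}, uniformly in
the coefficients. The inequality in \textup{(A3)} holds whenever the coefficients
in $O$ and $O'$ correspond under $\Phi$. Moreover, there is $\alpha\in(0,1)$ such
that
\begin{equation}\label{eq:holder}
 |e^{-tA_n}P_nf(x)-e^{-tA_n}P_nf(y)|
 \le C\Bigl(\frac{|x-y|+L^{-n}}{t^{1/d_w}}\Bigr)^{\alpha}\|f\|_\infty .
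\end{equation}
For fixed $t>0$, the kernels $p^n_t$ of $e^{-tA_n}P_n$ are bounded uniformly in
$n$ and in the coefficients.
\end{proposition}

\begin{proof}
Condition (A1) is clear. Rescale by $L^n$ and extend the coefficients to
$\tilde F$ by folding onto $L^nF_n$. Edges that cross a folding hyperplane are
given the coefficient $1$. The folding map does not increase distances. It sends
the process on $\tilde F$ to the process on $L^nF_n$, and the latter becomes the
process generated by $A_n$ when space is divided by $L^n$ and time by $\tau^n$.

On $\tilde F$, the Markov property gives
\[
 \mathbf E_xT_s\le t+\mathbf P_x(T_s>t)\sup_y\mathbf E_yT_{2s}.
\]
By (E1), $\mathbf P_x(T_s>cs^{d_w})\ge c$. Thus
$\mathbf E_x\exp(-T_s/s^{d_w})\le1-c$ for $s\ge1$, with a smaller $c$. Applying
this to successive displacements by $s$ gives
$\mathbf E_x\exp(-T_r/s^{d_w})\le Ce^{-cr/s}$. After folding and rescaling, this
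is~\eqref{eq:exit}.

Now (A2) and (A3) follow as in Lemma~\ref{lem:limit}. For (A3) we kill the process
when it reaches a cube of $\Q_{i+k}$ that touches $\partial O$. Up to that time it
sees only coefficients inside $O$. This change, and the identification of the
spaces, alter distances by $O(L^{-i-k})$ and therefore affect only the constant
$C$.

For (A4), extend $u$ to $\tilde F$ by folding. Apply (E2) to the balls of radius
$4L^{n-j}$ centred in the rescaled cubes of $\Q_j$. The enlarged balls have
bounded overlap and meet only a bounded number of copies of $L^nF_n$. Summing and
rescaling gives $b_j(u)\le Ca_n(u)$.

Finally, solutions of the heat equation on $L^nF_n$ extend by folding to solutions
on $\tilde F$. So the last two statements are the usual oscillation and mean value
estimates implied by (E3).
\end{proof}

For $\sigma=1$ all coefficients correspond under every chart, and (A5) is trivial.
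Theorem~\ref{thm:rate} therefore applies.

\begin{theorem}\label{thm:det}
Let $A_n$ be the renormalised graph Laplacians, or the renormalised Neumann
Laplacians on the pre-carpets, with $\sigma=1$. Then there are $\gamma>0$,
$\theta\in(0,1)$ and $C>0$ such that
\[
 \|(1+\gamma A_n)^{-1}P_n-(1+A)^{-1}\|\le C\theta^n .
\]
The eigenvalues and semigroups converge at the same rate, in the sense of
Corollary~\ref{cor:spec}.
\end{theorem}

\subsection{Resistances}

The resistance $\mathcal R_n$ is defined as follows. Its inverse is the minimum of
$\int_{L^nF_n}|\nabla u|^2\,dx$ over the functions with $u=0$ on $\{x_1=0\}$ and
$u=1$ on $\{x_1=L^n\}$.

\begin{theorem}\label{thm:res}
There are $c>0$ and $\theta'\in(0,1)$ such that
$\mathcal R_n=c\rho^n(1+O(\theta'^{\,n}))$.
\end{theorem}

\begin{proof}
We use the pre-carpet model with $\sigma=1$, and take $\gamma,\theta$ from
Theorem~\ref{thm:det}. By scaling, $\mathcal C_n=\gamma\rho^n/\mathcal R_n$ is the
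minimum of $\gamma a_n(u)$ subject to $u=0$ on $\{x_1=0\}$ and $u=1$ on
$\{x_1=1\}$. Let $h_n$ be the minimiser.

Let $j\ge2$ and $n\ge2j$. Put $K_0=\{x_1\le L^{-j}\}$, $K_1=\{x_1\ge1-L^{-j}\}$ and
$\nu=\tau^{2j}$, and consider the penalised problem
\[
 \mathcal P_n(j)=\min_u\Bigl(\gamma a_n(u)+\nu\int_{K_0}u^2\,d\mu
 +\nu\int_{K_1}(1-u)^2\,d\mu\Bigr).
\]
Define $\mathcal P_\infty(j)\in(0,\infty)$ in the same way, with $a$ in place of
$\gamma a_n$.

We first compare $\mathcal P_n(j)$ with $\mathcal C_n$. By symmetry, $h_n=1/2$ on
$\{x_1=1/2\}$. The maximum principle gives $h_n\le1/2$ on $\{x_1\le1/2\}$. For
$l\le n$, consider the function $h_{n-l}(\varphi_{F_0}(L^lx))$ on the slab
$F_n\cap\{x_1\le L^{-l}\}$. It is harmonic with reflecting boundary conditions,
and takes the values $0$ and $1$ at the two ends of the slab. It is at most $1/2$
on $\{x_1\le L^{-l-1}\}$. By comparison with this function, the supremum of $h_n$
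over the slab at least halves when $l$ increases by one. Hence $h_n\le2^{-j}$ on
$K_0$, and by symmetry $h_n\ge1-2^{-j}$ on $K_1$. Truncating $h_n$ at these levels
and rescaling its range to $[0,1]$ gives
\[
 \mathcal P_n(j)\le(1-2^{1-j})^{-2}\,\mathcal C_n .
\]

Conversely, the penalised minimiser $u$ takes values in $[0,1]$ and satisfies
$(\gamma A_n+\nu)u=0$ inside $K_0$. By~\eqref{eq:exit}, we have
$u\le\eps_j=Ce^{-cL^j}$ on $\{x_1\le L^{-j}/2\}$. Likewise $u\ge1-\eps_j$ near the
opposite face. For large $j$, truncation gives
$\mathcal C_n\le(1-2\eps_j)^{-2}\mathcal P_n(j)$.

Next, let $U=\nu\1_{K_0\cup K_1}$, $G_n=(\gamma A_n+U)^{-1}$ and $G=(A+U)^{-1}$.
Since $\mu(K_0)\ge m^{-j}$, condition (A4) for $b_0$ gives
$\|G_n\|+\|G\|\lesssim m^j$. We have
\begin{gather*}
 \mathcal P_n(j)=\nu\mu(K_1)-\nu^2\ip{G_n\1_{K_1}}{\1_{K_1}},\\
 G_n-G=\bigl(1-G_n(U-1)\bigr)\bigl(R^n(\gamma)-R\bigr)\bigl(1-(U-1)G\bigr).
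\end{gather*}
Thus $|\mathcal P_n(j)-\mathcal P_\infty(j)|\lesssim(\tau^8m^2)^j\theta^n$.

Using one large fixed $j$, we see that $\mathcal C_n$ is bounded above and away
from $0$. Therefore, for all large $j$ and all $n\ge2j$,
\[
 |\mathcal C_n-\mathcal P_\infty(j)|\lesssim2^{-j}+(\tau^8m^2)^j\theta^n .
\]
Apply this to $n$ and $n+1$ with the same $j=\lfloor\eps n\rfloor$, where $\eps>0$
is small. It follows that $|\mathcal C_{n+1}-\mathcal C_n|$ decays geometrically,
which proves the theorem.
\end{proof}

\section{Carpets with random coefficients}\label{sec:random}

We now let the coefficients $\sigma_e$ in either model be independent. Their common
law is supported in $[1/\Lambda,\Lambda]$ and does not depend on $n$. No smallness
of the contrast is assumed. The joint law of different levels is arbitrary. For
instance, all levels may be cut out of one environment on $\tilde F$.

A single realisation has none of the symmetries of the carpet. However, for each
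chart we can couple two environments so that their coefficients in $O$ and $O'$
correspond. By Proposition~\ref{prp:models}, conditions (A1)--(A4) hold. It remains
to verify (A5).

\subsection{Concentration}

\begin{proposition}\label{prp:conc}
Let $\alpha$ be as in~\eqref{eq:holder}. If $\|f\|_\infty\le1$, then
$\Var\ip{R^n(1)f}f\lesssim L^{-\alpha n}$. Moreover, \textup{(A5)} holds.
\end{proposition}

\begin{proof}
Write $a_n(u)=\sum_e\sigma_eg_e(u)$, where $g_e(u)\ge0$ is the unweighted energy of
the edge or cube $e$. The random variable in question is
\[
 Z=\ip{R^n(1)f}f=\max_w\bigl(2\ip fw-\|w\|^2-a_n(w)\bigr).
\]
The maximiser $u=R^n(1)f$ satisfies $|u|\le1$ and $a_n(u)\le1$.

Let $Z_e$ be obtained by resampling $\sigma_e$. Using $u$ as a competitor shows
that $Z-Z_e\le\Lambda g_e(u)$. The Efron--Stein inequality
\cite[Theorem~3.1]{BLM} gives
\begin{equation}\label{eq:ES}
 \Var Z\le\sum_e\E(Z-Z_e)_+^2\le\Lambda^2\,\E\sum_eg_e(u)^2
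 \le\Lambda^3\,\E\max_eg_e(u).
\end{equation}

To bound $g_e(u)$, let $[y_0,y_1]$ be the smallest interval containing the values
of $u$ on $e$. Integrating~\eqref{eq:holder} against $e^{-t}\,dt$ gives
$y_1-y_0\lesssim L^{-\alpha n}$. Put $w=\bigl((y_0\vee u)\wedge y_1\bigr)-y_0$.
Since $w$ is a non-decreasing function of $u$, every edge or cube contributes a
non-negative amount to $a_n(u,w)$. The contribution of $e$ is $\sigma_eg_e(u)$.
Hence
\[
 \sigma_eg_e(u)\le a_n(u,w)=\ip{f-u}w\le2(y_1-y_0)\lesssim L^{-\alpha n}.
\]
Together with~\eqref{eq:ES}, this proves the first assertion.

Put $Y=R^n(1)-\E R^n(1)$. By polarisation,
$\E\ip{Y\1_Q}{\1_{Q'}}^2\lesssim L^{-\alpha n}$ for all $Q,Q'\in\Q_j$. We estimate
$\Pi_jY\Pi_j$ by its Hilbert--Schmidt norm in the orthonormal basis
$(m^{j/2}\1_Q)$, and the remainder by~\eqref{eq:cpt}. This gives
\[
 \E\|Y\|^2\lesssim m^{4j}L^{-\alpha n}+\tau^{-j}\qquad(j\le n).
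\]
Choosing $j=\lfloor\eps n\rfloor$ with small $\eps>0$ proves (A5).
\end{proof}

\subsection{Homogenisation}

\begin{theorem}\label{thm:hom}
Let $F$ be a generalised Sierpi\'nski carpet. Consider the graph model or the
pre-carpet model with i.i.d.\ coefficients in $[1/\Lambda,\Lambda]$. There are
deterministic constants $\gamma>0$, $\theta\in(0,1)$ and $C>0$ such that
\[
 \E\,\bigl\|(1+\gamma A_n)^{-1}P_n-(1+A)^{-1}\bigr\|^2\le C\theta^{2n}.
\]
Moreover, the following statements hold almost surely.
\begin{enumerate}[\upshape(a)]
\item For all sufficiently large $n$,
\[
 \bigl\|(1+\gamma A_n)^{-1}P_n-(1+A)^{-1}\bigr\|\le\theta^n,\qquad
 \sup_k\Bigl|\frac1{1+\gamma\lambda_k^n}-\frac1{1+\lambda_k}\Bigr|\le\theta^n .
\]
\item For all sufficiently large $n$ and all $t>0$,
\[
 \|p^n_{\gamma t}-p_t\|_{L^\infty(F\times F)}\le C_t\theta^n .
\]
In particular, the semigroups converge at this rate in operator norm on $L^p$, for
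every $p\in[1,\infty]$.
\item If $x_n\to x\in F$, then the process generated by $\gamma A_n$ and started at
$x_n$ converges in law, in the Skorokhod space, to the diffusion generated by $A$
and started at $x$.
\end{enumerate}
\end{theorem}

\begin{proof}
The scheme is admissible by Propositions~\ref{prp:models} and~\ref{prp:conc}. The
first estimate and (a) follow from Theorem~\ref{thm:rate} and
Corollary~\ref{cor:spec}, after increasing $\theta$.

For fixed $t$, the kernels $p^n_{\gamma t}$ are uniformly bounded.
By~\eqref{eq:holder} and the semigroup property, they oscillate by at most
$C_tL^{-\alpha j}$ on $Q\times Q'$, where $Q,Q'\in\Q_j$ and $j\le n$. The same is
true of $p_t$, after decreasing $\alpha$ if necessary, by the H\"older estimate
that follows from Theorem~\ref{thm:known}(c). The averages of the two kernels over
$Q\times Q'$ differ by at most $m^j\|e^{-t\gamma A_n}P_n-e^{-tA}\|$. By
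Corollary~\ref{cor:spec},
\[
 \|p^n_{\gamma t}-p_t\|_\infty\le C_t\bigl(L^{-\alpha j}+m^j\Delta_n\bigr).
\]
Taking $j=\lfloor\eps n\rfloor$ with small $\eps>0$, and increasing $\theta$ once
more, gives (b).

Part (b) and the continuity of $p_t$ imply convergence of the finite dimensional
distributions. By~\eqref{eq:exit}, the process generated by $A_n$ satisfies
\[
 \sup_x\mathbf P_x(T_r\le t)\le C\exp\bigl(-cr/s_n(t)\bigr).
\]
For each $r>0$, the right side tends to $0$ as $n\to\infty$ and then $t\to0$. The
strong Markov property and Aldous' criterion give tightness. This proves (c).
\end{proof}

\begin{remark}
The law of the coefficients enters the limit only through the number $\gamma$.
Constant coefficients are a special case, so (b) and (c) also hold for the
approximations in Theorem~\ref{thm:det}.
\end{remark}

\end{document}
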